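\documentclass{amsart}
\usepackage{amssymb,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\nc}[1]{N\!C_{#1}}
\newcommand{\Min}{\operatorname{Min}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\title[CAT(0) Actions and Complex Braid Groups]{CAT(0) Actions and the Braid Groups of Well-Generated Complex Reflection Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the braid group of the complex reflection group $G(d,d,n)$, for $d\geq3$ and $n\geq4$, has no geometric action on a CAT(0) space, and that the same is true for $G_{29}$, $G_{33}$ and $G_{34}$. Together with known results, this decides the CAT(0) property for the braid groups of all non-real irreducible well-generated reflection groups except $G(d,1,n)$ with $n\geq7$, whose braid groups have finite index in classical braid groups. We first prove that the translation lengths of the noncrossing partitions are rigid. We then use quasiflats to rule out a short triangle that the noncrossing partition lattice forces at infinity.
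\end{abstract}

\maketitle

\section{Introduction}
Let $W$ be a well-generated complex reflection group, and let $B(W)$ be its braid group. The lattice $\nc{W}$ of noncrossing partitions is the lattice of simple elements of a Garside structure on $B(W)$ \cite{bessis03,BC,bessis15}, and a quotient of its order complex, the \emph{dual braid complex}, is a classifying space for $B(W)$. The topology of this lattice is well understood: M\"uhle \cite{muehle} proved that it is EL-shellable for the non-real groups, which completed the earlier work on real groups. Much less is known about its geometry. Call a group \emph{CAT(0)} if it acts geometrically, that is, properly and cocompactly by isometries, on a CAT(0) space. Brady and McCammond \cite{BM} proposed to use noncrossing partitions to show that braid groups are CAT(0).

We prove that for $G(d,d,n)$ in rank at least four, and for three exceptional groups, this fails for every space and every metric.

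\begin{theorem}\label{thm:main}
Let $W$ be $G(d,d,n)$ with $d\geq3$ and $n\geq4$, or one of $G_{29}$, $G_{33}$ and $G_{34}$. Then $B(W)$ is not a CAT(0) group.
\end{theorem}

In the positive direction the following is known; see \cite{PV} for a recent account.

\begin{theorem}[\cite{BM,HKS,jeong}]\label{thm:known}
The classical braid groups on at most seven strands are CAT(0).
\end{theorem}

The two theorems combine into a classification.

\begin{theorem}\label{thm:all}
Let $W$ be an irreducible well-generated complex reflection group which is neither real nor of the form $G(d,1,n)$ with $n\geq7$. Then $B(W)$ is CAT(0) if and only if $W$ has rank at most three, or $W=G(d,1,n)$, or $W=G_{32}$.
\end{theorem}

We do not settle the conjecture that all classical braid groups are CAT(0). It would remove the restriction on $G(d,1,n)$ from Theorem~\ref{thm:all}.

The closest earlier negative results concern particular complexes. Choi \cite{choi} excluded a class of piecewise Euclidean metrics on the dual braid complexes of types $D_4$ and $F_4$. Brady and McCammond \cite{BM} found short loops, which they call short spindles, for the orthoscheme metric in types $D_4$, $F_4$ and $H_4$. The triangle in our proof is a short spindle, and our task is to turn it into an obstruction for the group. Translation lengths have been used to obstruct CAT(0) actions by Gersten \cite{gersten} and by Kapovich and Leeb \cite{KL}, and Crisp and Paoluzzi \cite{CP} studied the rigidity of low-dimensional actions of the four-strand braid group. An Artin group on 116 generators which is not CAT(0) was recently announced in \cite{openai}.

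Section~\ref{sec:prelim} collects what we need about dual braid monoids and CAT(0) spaces. In Section~\ref{sec:lengths} we show that the CAT(0) property passes to parabolic subgroups, and we prove an identity for translation lengths. Both results hold for every $W$. Section~\ref{sec:gddn} treats $G(d,d,n)$, and Section~\ref{sec:exc} treats the exceptional groups. Section~\ref{sec:app} records two consequences.

\section{Preliminaries}\label{sec:prelim}

\subsection{Noncrossing Partitions}
We refer to \cite{LT} for complex reflection groups. Let $W$ be irreducible and well-generated, and let $\gamma$ be a Coxeter element. The lattice $\nc{W}$ is the interval $[1,\gamma]$ of the absolute order, graded by the reflection length $\ell$.

For $u\in\nc{W}$, the fixed space of $u$ has codimension $\ell(u)$. Its pointwise stabilizer $W_u$ is a parabolic subgroup in which $u$ is a Coxeter element, and $[1,u]=\nc{W_u}$. We call $W_u$ the \emph{type} of $u$. Every parabolic subgroup is conjugate to some $W_u$. See \cite{bessis15,ripoll} for these facts. The choice of Coxeter element is immaterial \cite{RRS}. By the atoms and coatoms of $u$ we mean those of $[1,u]$.

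\subsection{Dual Braid Monoids}
The \emph{dual braid monoid} $M$ is generated by $\nc{W}$, subject to the relations $u\cdot v=w$ whenever $uv=w$ in $W$ and $\ell(u)+\ell(v)=\ell(w)$. It is a Garside monoid with Garside element $\gamma$, and its group of fractions is $B(W)$ \cite{bessis15}. We regard $\nc{W}$ as the set of \emph{simple} elements of $B(W)$. Left divisibility $\preceq$ is a lattice order on $M$ which extends the order of $\nc{W}$, and $\ell$ extends to a homomorphism $B(W)\to\Z$. We write $x^g=g^{-1}xg$.

Let $M_v$ and $B_v$ be the submonoid and the subgroup generated by $[1,v]$. We use the following standard facts.
\begin{enumerate}[(G1)]
\item The monoid $M_v=B_v\cap M$ is the dual braid monoid of $W_v$. It is closed under divisors, and $M_v\cap\nc{W}=[1,v]$. Moreover $B_u\cap B_v=B_{u\wedge v}$. See \cite{godelle}.
\item Conjugation by $v$ permutes $[1,v]$. We fix $N\geq1$ such that $z_v=v^N$ is central in $B_v$ for every $v$.
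\item The group $B_v$ has a finite classifying space of dimension $\ell(v)$ \cite{CMW}.
\item For $u\leq v$ put $\partial u=u^{-1}v$, where $v$ will be clear from the context. Then $u\wedge\partial u=1$. Hence a product $x_1x_2\cdots x_k$ with $v\geq x_1\geq\cdots\geq x_k>1$ is in Garside normal form, and it determines its factors.
\end{enumerate}

\subsection{CAT(0) Spaces}
Let a group $G$ act geometrically on a CAT(0) space $Y$. An element $g$ of infinite order is hyperbolic. We write $|g|$ for its translation length and $g^+\in\partial Y$ for the attracting endpoint of its axes. The boundary $\partial Y$ always carries the angular metric $\angle$.
\begin{enumerate}[(C1)]
\item For $A\leq G$ free abelian of rank $k$, we have $\Min(A)=\R^k\times Y_A$. The group $A$ acts as a lattice on $\R^k$ and trivially on $Y_A$. Its centralizer preserves the splitting, acting by translations on $\R^k$ and semisimply on $Y_A$ \cite[II.6, II.7]{BH}. The centralizer of $g$ is cocompact on $\Min(g)$ \cite{ruane}.
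\item The space $\partial Y$ is CAT(1). Boundaries of closed convex subsets embed isometrically, and the boundary of a product is a spherical join \cite[II.9]{BH}. In a CAT(1) space, local geodesics of length at most $\pi$ are geodesics, and closed local geodesics have length at least $2\pi$.
\item The maximal dimension of a flat in $Y$ is $1+\dim\partial Y$, where $\dim$ is the geometric dimension \cite[Theorem~C]{kleiner}.
\item An isometrically embedded circle of length $2\pi$ in $\partial Y$ that bounds no unit hemisphere is the boundary of a flat plane \cite[Proposition~2.1]{leeb}.
\end{enumerate}

A \emph{quasiflat} is the image of a quasi-isometric embedding of $\R^2$.

\begin{theorem}[{\cite[Theorem~1.1]{BKS}}]\label{thm:bks}
Let $K$ be a proper piecewise Euclidean CAT(0) $2$-complex with cocompact isometry group. Every quasiflat in $K$ is at finite Hausdorff distance from a subset $S$ that is locally isometric to $\R^2$ outside a compact set.
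\end{theorem}

The set $S$ is obtained as the support of a locally finite $2$-cycle, so it is a subcomplex.

\section{Translation Lengths of Noncrossing Partitions}\label{sec:lengths}

\subsection{The Setup}
For $1\neq v\in\nc{W}$ put $\bar B_v=B_v/\langle z_v\rangle$. A \emph{model of $v$} is a CAT(0) space with a geometric action of $\bar B_v$. If $B_v$ acts geometrically on a CAT(0) space, then $\Min(z_v)=\R\times Y$, and $Y$ is a model of $v$ \cite[II.6.10]{BH}. Conversely, given a model $Y$, the group $B_v$ acts geometrically on $\R\times Y$, where it acts on $\R$ through $\ell$. Thus $B_v$ is CAT(0) if and only if $v$ has a model.

Let $Y$ be a model of $v$. By (G4), a chain $1<u_1<\cdots<u_k<v$ gives a basis $z_{u_1},\ldots,z_{u_k}$ of a free abelian subgroup of $\bar B_v$. For comparable $u,u'\leq v$, let $\langle u,u'\rangle$ be $N^{-2}$ times the inner product of the translation vectors of $z_u$ and $z_{u'}$. Then $\langle u,u\rangle=|u|^2$, and for $1<u\leq u'<v$ we have
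\[
\langle u,u'\rangle=|u|\,|u'|\cos\angle(u^+,u'^+).
\]
The group $B_{u'}$ acts by translations on the $\R$-factor of $\Min(z_{u'})$, and $u$ translates by $\langle u,u'\rangle/|u'|$. Hence $\langle\,\cdot\,,u'\rangle$ extends to a homomorphism $B_{u'}\to\R$.

\subsection{Parabolic Subgroups}

\begin{lemma}\label{lem:parabolic}
Let $Y$ be a model of $v$, and let $u\neq1$ be a coatom of $v$. Then $B_u$ acts geometrically on $\Min(z_u)=\R\times Y_u$, and $Y_u$ is a model of $u$. Consequently, if $B(W)$ is CAT(0), then every nontrivial element of $\nc{W}$ has a model.
\end{lemma}
\begin{proof}
We claim that if $g\in B_v$ and $g^{-1}u^Ng\in M_v$, then $g\in B_u\langle v\rangle$. After multiplying by a power of $z_v$ we may assume $g\in M_v$. We induct on $\ell(g)$, for all coatoms at once. Suppose $g\neq1$, and let $t\preceq g$ be an atom. If $t\leq u$, then $t$ commutes with $u^N$, and we pass to $t^{-1}g$.

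Otherwise $t\vee u=v$. Both $t$ and $u$ divide $u^Ng=g(g^{-1}u^Ng)$, so $v$ does, and $\partial u\preceq u^{N-1}g$. Now $\partial u$ is again an atom not below $u$. Repeating the argument gives $\partial u\preceq g$. Write $g=u^{-1}vg'$ with $g'\in M_v$. Then $g'^{-1}(u^v)^Ng'\in M_v$, so $g'\in B_{u^v}\langle v\rangle$ by induction. The claim follows.

By (G1), $B_u$ embeds in $\bar B_v$. An element that commutes with $z_u$ in $\bar B_v$ does so in $B_v$, as one sees by applying $\ell$. So $B_u$ has finite index in the centralizer of $z_u$ in $\bar B_v$, and (C1) gives the result.
\end{proof}

\subsection{Two Constraints}

\begin{lemma}\label{lem:straight}
Let $Y$ be a model of $v$, where $n=\ell(v)\geq3$.
\begin{enumerate}[(i)]
\item We have $\dim\partial Y\leq n-2$.
\item Suppose two maximal chains of $[1,v]$ differ in a single element, which is $u$ in one and $u'$ in the other. Let $A\leq\bar B_v$ be generated by the elements $z_x$ with $x$ in both chains. Then $z_u$ and $z_{u'}$ are hyperbolic on $Y_A$, and their attracting points in $\partial Y_A$ are at angle $\pi$.
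\end{enumerate}
\end{lemma}
\begin{proof}
(i) Otherwise $\R\times Y$ contains $\R^{n+1}$, by (C3). By (G3) this flat embeds quasi-isometrically in a uniformly contractible $n$-dimensional complex, and the map can be chosen continuous. Pulling back a fine open cover gives a uniformly bounded open cover of $\R^{n+1}$ of multiplicity at most $n+1$. This contradicts Lebesgue's covering theorem.

(ii) The group $A$ has rank $n-2$, and adjoining $z_u$ or $z_{u'}$ increases the rank. So both elements are hyperbolic on $Y_A$. Suppose their attracting points coincide. By properness there are integers $l_j\to\infty$ such that the elements $z_{u'}^{-l_j}z_u^j$ lie in finitely many cosets of $A$. Hence $z_u^p\in z_{u'}^qA$ for some $p,q>0$. Lift this relation to $B_v$, and move the factors with negative exponents to the other side. We obtain two normal forms of the same element, only one of which involves $u$. This contradicts (G4).

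So the two points are distinct. If their angle were less than $\pi$, then $\partial Y$ would contain the join of an arc with a unit sphere of dimension $n-3$. This contradicts (i).
\end{proof}

Lemma~\ref{lem:straight} will bound certain angles from below. The next identity bounds them from above.

\begin{lemma}\label{lem:average}
Let $Y$ be a model of $v$, where $n=\ell(v)\geq3$. If $\mathbb{E}$ denotes the average over all factorizations $v=t_1t_2\cdots t_n$ into atoms, then
\[
(n-1)\,\mathbb{E}|t_1t_2|^2=2(n-2)\,\mathbb{E}|t_1|^2.
\]
\end{lemma}
\begin{proof}
For each atom $t$, let $\beta_t$ be $-|t|$ times a Busemann function of $t^+$. If $t^g$ is also an atom, then $\psi(t,g)=\beta_t(gy)-\beta_{t^g}(y)$ does not depend on $y\in Y$. We have $\psi(t,t)=|t|^2$, and
\[
\psi(t,gh)=\psi(t,g)+\psi(t^g,h)
\]
whenever the terms are defined. For $t\leq u\leq v$ this gives
\[
\sum_{j=0}^{N-1}\psi\bigl(t^{u^j},u\bigr)=\psi(t,z_u)=N\langle t,u\rangle.
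\]
The distribution of $t_1$ is invariant under conjugation by $v$, and $z_v$ acts trivially. Hence $\mathbb{E}\,\psi(t_1,v)=0$.

If $u$ has rank two, then $t\mapsto t^{-1}u$ permutes its atoms, and $\langle t,u\rangle+\langle t^{-1}u,u\rangle=|u|^2$. So the mean of $\psi(t,u)$ over the atoms of $u$ is $|u|^2/2$. Hence $\mathbb{E}\,\psi(t_1,t_1t_2)=\frac12\mathbb{E}|t_1t_2|^2$.

Now put $s_1=t_1$ and $s_{i+1}=s_i^{t_{i+1}}$. Hurwitz moves show that each $s_i$ is an atom, and that for $1\leq i<n$ the map
\[
(t_1,\ldots,t_n)\mapsto(s_i,t_{i+1},\ldots,t_n,t_2^v,\ldots,t_i^v)
\]
permutes the factorizations of $v$. The cocycle rule gives
\[
\psi(t_1,v)=|t_1|^2+\sum_{i=1}^{n-1}\bigl(\psi(s_i,s_it_{i+1})-|s_i|^2\bigr).
\]
Averaging yields $0=\mathbb{E}|t_1|^2+(n-1)\bigl(\frac12\mathbb{E}|t_1t_2|^2-\mathbb{E}|t_1|^2\bigr)$.
\end{proof}

\section{The Braid Groups of $G(d,d,n)$}\label{sec:gddn}
We first study arbitrary models in rank three. Proposition~\ref{prop:rigid} determines their translation lengths, and Proposition~\ref{prop:corner} shows that coatoms without a common atom are far apart at infinity. In rank four these two facts will be incompatible.

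\subsection{Rigidity in Rank Three}
Call $v\in\nc{W}$ \emph{special} if it has type $G(e,e,3)$ for some $e\geq2$. This includes $A_3=G(2,2,3)$. Until the end of Section~\ref{sec:flats} we fix a special element $v$ and a model $Y$ of $v$.

The atoms of $v$ can be named $a_j$ for $j\in\Z/2e$ and $b_j$ for $j\in\Z/2$, in such a way that the coatoms and their factorizations are
\begin{equation}\label{eq:relations}
A_j=a_ja_{j+1}=a_{j+1}b_j=b_ja_j\qquad\text{and}\qquad D_j=a_ja_{j+2}.
\end{equation}
Here $D_j$ depends only on the parity of $j$. See \cite{BC} or \cite[Section~3]{muehle}. Moreover $v=a_ja_{j+1}a_{j+2}$ for every $j$. It follows that
\[
a_j^v=a_{j+3},\qquad \partial A_j=a_{j+2},\qquad \partial D_j=b_{j+1}.
\]
All atoms are conjugate in $B_v$. The atoms of $A_j$ are permuted transitively by $A_j$. Those of $D_j$ are permuted transitively by $\langle D_j,v^2\rangle$, since these generators shift indices by $4$ and $6$, and this group centralizes $D_j$. Therefore
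\begin{equation}\label{eq:half}
\langle t,u\rangle=\tfrac12|u|^2\qquad\text{whenever }1<t<u<v.
\end{equation}
The same argument proves \eqref{eq:half} in a model of any element above $v$.

Let $\Gamma$ be the Hasse diagram of the open interval $(1,v)$. We map $\Gamma$ to $\partial Y$ by sending a vertex $x$ to $x^+$ and edges to geodesics. By Lemma~\ref{lem:straight}(ii), paths without backtracking are sent to local geodesics.

\begin{proposition}\label{prop:rigid}
All atoms and coatoms of $v$ have the same translation length in $Y$, and every edge of $\Gamma$ is sent to an arc of length $\pi/3$.
\end{proposition}
\begin{proof}
Let $\lambda$ be the translation length of the atoms. By \eqref{eq:half}, every edge at a coatom $u$ has length $\theta(u)\in(0,\pi/2)$, where $\cos\theta(u)=|u|/(2\lambda)$. Conjugation by $v$ gives $\theta(A_j)=\theta(A_{j+3})$ and $\theta(D_0)=\theta(D_1)$. Write the four angles $\theta(A_0)$, $\theta(A_1)$, $\theta(A_2)$, $\theta(D_0)$ in increasing order as $\theta_1\leq\theta_2\leq\theta_3\leq\theta_4$.

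Of the $8e$ factorizations of $v$, three have $t_1t_2=A_j$ and $e$ have $t_1t_2=D_j$, for each $j$. Lemma~\ref{lem:average} therefore says that $\sum_i\cos^2\theta_i=1$.

The atoms $a_0,a_1,b_1$ form a hexagon in $\Gamma$ with $A_{-1},A_0,A_1$. The atoms $a_j,a_{j+1},a_{j+2}$ form one with $A_j,A_{j+1},D_j$. These hexagons give closed local geodesics, so any three of the four angles have sum at least $\pi$.

Put $\alpha=\pi-\theta_2-\theta_3$, so that $0<\alpha\leq\theta_1$. Since $\alpha,\theta_2,\theta_3$ are the angles of an acute triangle,
\[
\tan\alpha\tan\theta_2\tan\theta_3=\tan\alpha+\tan\theta_2+\tan\theta_3\leq3\tan\theta_3.
\]
Thus $\cos\theta_3=\sin\alpha\sin\theta_2-\cos\alpha\cos\theta_2\leq2\cos\alpha\cos\theta_2$, with equality only if the triangle is equilateral. Hence
\[
1\leq\cos^2\alpha+\cos^2\theta_2+2\cos^2\theta_3=1-\cos\theta_3\,(2\cos\alpha\cos\theta_2-\cos\theta_3)\leq1.
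\]
Equality holds throughout, so all four angles are $\pi/3$.
\end{proof}

\subsection{Flats in Rank Three}\label{sec:flats}
Let $K$ be the $2$-complex with vertex set $B_v/\langle v\rangle$ and with triangles $\{g,gt,gu\}$ for $g\in B_v$ and $1<t<u<v$. Here and below we name a coset by a representative. This complex is contractible \cite{bestvina,CMW}. Its vertex links are copies of $\Gamma$, which has girth at least six because $[1,v]$ is a lattice. With equilateral triangles of side one, $K$ is therefore a model of $v$. This paragraph applies to any element of rank three.

The next result transfers a property of $K$ to the arbitrary model $Y$.

\begin{proposition}\label{prop:flat}
Let $u$ be a coatom of $v$, and let $F\subseteq Y$ be a flat plane with $u^+\in\partial F$. Then every point of $\partial F$ at angle at most $\pi/3$ from $u^+$ lies in $\partial\Min(z_u)$.
\end{proposition}
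\begin{proof}
Since $v$ has finite order in $\bar B_v$, it fixes a point $y\in Y$. The map $g\mapsto gy$ is a quasi-isometry from the vertex set of $K$ to $Y$, so $F$ corresponds to a quasiflat in $K$. Let $S$ be the subcomplex given by Theorem~\ref{thm:bks}. With finitely many exceptions, the link in $S$ of a vertex is a hexagon. Hexagons embed isometrically in $\Gamma$, so straight paths in $S$ that avoid the exceptional vertices are geodesics of $K$. We proceed in five steps.

\smallskip
(i) \emph{Half-planes.} Let $\rho\subseteq S$ be a geodesic ray of $K$, and let $p$ be a point far along it. A straight path in $S$ that leaves $p$ at angle at most $\pi/2$ from the forward direction of $\rho$ stays at distance at least $d(\rho(0),p)$ from $\rho(0)$. So it never meets an exceptional vertex. These paths sweep out a locally isometric, hence isometric, copy of a Euclidean half-plane in $S$. It contains the tail of $\rho$, and its boundary is perpendicular to $\rho$ at $p$.

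\smallskip
(ii) \emph{Bands along the axis of $u$.} A \emph{band} is a flat row of triangles between two parallel edge paths. The edge path $\Lambda=(u^j)_{j\in\Z}$ is a geodesic, because $\partial u$ and $u$ are at least three edges apart in $\Gamma$.

Consider a band along a line or ray $(bu^j)_j$ with $b\in B_u$. Its opposite vertices are $bu^jx_j$, for atoms $x_j\leq u$. Consecutive ones are adjacent, and they differ by $(x_j^{-1}u)x_{j+1}\in M_u$. This element has length two, so adjacency makes it simple, and by (G1) it equals $u$. The opposite side of the band is therefore $(bx_0u^j)_j$, which has the same form.

\smallskip
(iii) \emph{A sector in $S$.} Since $u^+\in\partial F$, the ray $\Lambda^+=(u^j)_{j\geq0}$ stays at bounded distance from $S$. The complex $S$ has finitely many components: it has quadratic growth, and a component without exceptional vertices is a flat plane. Choose vertices in one component that go to infinity near $\Lambda^+$, and join them to a base vertex by shortest paths in $S$. After its last exceptional vertex each path is a geodesic of $K$. A subsequence of these geodesics converges to a ray $\rho\subseteq S$ asymptotic to $\Lambda^+$.

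In the half-plane given by (i), the ray $\rho$ is parallel to an edge direction. Indeed, a subsequence of the translates $u^{-j}\rho$ converges to a line that bounds a flat strip with $\Lambda$, and the triangles tile this strip in rows parallel to $\Lambda$. So we may replace $\rho$ by a parallel edge ray.

The vertices $z_u^{-k}\rho(kN)$ lie in a finite set. Hence there are $k$ and infinitely many $k'>k$ such that $z_u^{k'-k}$ sends $\rho(kN)$ to $\rho(k'N)$. The distance between these vertices is the translation length of $z_u^{k'-k}$ in $K$. So a tail of $\rho$ lies on a line parallel to $\Lambda$. The strip between the two lines is a union of bands, and by (ii) the tail has the form $(bu^j)_{j\geq0}$ with $b\in B_u$.

The group $B_u$ preserves $u^+$ and $\Min(z_u)$. After translating $F$ by one of its elements, we may assume by (i) that $S$ contains a flat sector $Q$ of angle $2\pi/3$, with apex $1$, bisected by $\Lambda^+$. By (ii), the edge rays of $Q$ parallel to $\Lambda^+$ are $(g_ku^j)_{j\geq0}$ for $k\in\Z$, where $g_k\in B_u$ and $g_0=1$.

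\smallskip
(iv) \emph{Coordinates in $F$.} Choose orthonormal coordinates $(\xi,\eta)$ on $F$ with the $\xi$-axis pointing to $u^+$. If $g$ is a vertex of $S$, then $gy$ is uniformly close to $F$, so it has coordinates up to bounded error. For $g\in B_u$, comparing Busemann functions of $u^+$ and using \eqref{eq:half} gives
\begin{equation}\label{eq:xi}
\xi(gy)=\tfrac12|u|\,\ell(g)+O(1).
\end{equation}
The points $g_ku^jy$, for $j\in\Z$, are uniformly close to an axis of $z_u$ that depends only on $k$. Hence there are numbers $\eta_k$ such that $\eta(g_ku^jy)=\eta_k+O(1)$ whenever $g_ku^j\in S$. The rays of $Q$ with indices $k$ and $k'$ are at distance $\frac{\sqrt3}{2}|k-k'|$. So $k\mapsto\eta_k$ is a quasi-isometric embedding $\Z\to\R$, and it sends the two ends of $\Z$ to different ends of $\R$.

By symmetry it suffices to treat the side $\eta>0$, and we may assume $\eta_k\to+\infty$ as $k\to+\infty$. By convexity it suffices to find a point of $\partial F\cap\partial\Min(z_u)$ on this side at angle $\pi/3$ or $\pi/2$ from $u^+$. Note that $B_uy$ is at bounded distance from $\Min(z_u)$.

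For $k\geq0$ we have $g_k=t_1\cdots t_k$ with atoms $t_i\leq u$. No product $t_kt_{k+1}$ is simple, since the ray $(g_k)_{k\geq0}$ is straight. If $t_k=t$ for all $k>m$, then $g_ky$ converges to $g_mt^+$. This point is at angle $\pi/3$ from $u^+$ by Proposition~\ref{prop:rigid}, and we are done.

\smallskip
(v) \emph{A second sector.} Suppose that $(t_k)$ is not eventually constant. By (i), for large $m$ the complex $S$ contains a flat sector $Q'$ of angle $\pi/3$ along $(g_k)_{k\geq m}$, on the side away from $Q$. In its first band, the triangle on the edge from $g_{k-1}$ to $g_k$ has third vertex $g_{k-1}w_k=g_kx_k$. Here $w_k=t_kx_k$ is a coatom different from $u$, so $x_k\not\leq u$. Consecutive third vertices are adjacent, which means that
\begin{equation}\label{eq:band}
w_{k+1}=t_{k+1}\vee x_k.
\end{equation}

We claim that $x_k=\partial u$ for all $k>m$. Observe that $t\,\partial u$ is simple for every atom $t\leq u$. So $x_k=\partial u$ implies $x_{k+1}=\partial u$, by \eqref{eq:band}. Conversely, suppose $x_{k+1}=\partial u\neq x_k$. Then the two atoms $x_k$ and $\partial u$ lie below both $w_{k+1}$ and $\partial t_k$. Hence $w_{k+1}=\partial t_k$, and $t_kt_{k+1}$ is simple, which is false. It is thus enough to prove the claim for one $k>m$. We use \eqref{eq:relations}.
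\begin{itemize}
\item Let $u=A_j$. The only possible changes of letter in $(t_k)$ are $a_j\to b_j\to a_{j+1}\to a_j$, so $(t_k,t_{k+1})=(a_j,b_j)$ for some $k>m$. Then $x_k$ is $b_{j+1}$ or $a_{j+2}$. No coatom lies above both $b_j$ and $b_{j+1}$, so $x_k=a_{j+2}=\partial u$.
\item Let $u=D_j$. Choose $k>m$ with $(t_k,t_{k+1})=(a_i,a_{i'})$ and $i'\neq i$. Then also $i'\neq i+2$, and $x_k$ is $a_{i+1}$ or $b_{i+1}$. No coatom lies above both $a_{i+1}$ and $a_{i'}$, so $x_k=b_{i+1}=\partial u$.
\end{itemize}

The opposite side of the band is therefore $(g_ku^{-1})_{k\geq m+1}$. Its letters $ut_ku^{-1}$ are again atoms of $u$ and are not eventually constant, and the band just found lies on the side of the coatom $u$. By induction, $Q'$ contains $g_ku^{-j}$ for $0\leq j\leq k-m$. Take $j=\lfloor k/2\rfloor$ with $k$ large. By \eqref{eq:xi}, the point $g_ku^{-j}y$ has coordinates $(O(1),\eta_k+O(1))$. These points converge to a point of $\partial F\cap\partial\Min(z_u)$ at angle $\pi/2$ from $u^+$, as required.
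\end{proof}

\begin{proposition}\label{prop:corner}
If $u$ and $u'$ are coatoms of $v$ with $u\wedge u'=1$, then $\angle(u^+,u'^+)>2\pi/3$ in $\partial Y$.
\end{proposition}
\begin{proof}
Every $A_i$ shares an atom with every $D_j$. So $\Gamma$ contains a path $u,t,w,t',u'$ without backtracking. Its image is a local geodesic of length $4\pi/3$, and hence $\angle(u^+,t'^+)=\angle(t^+,u'^+)=\pi$.

Suppose $\angle(u^+,u'^+)\leq2\pi/3$. Then equality holds, and the paths $u^+,u'^+,t'^+$ and $u'^+,u^+,t^+$ are geodesics. We obtain a closed local geodesic of length $2\pi$, which is an isometrically embedded circle. By Lemma~\ref{lem:straight}(i) and (C4) it bounds a flat plane. By Proposition~\ref{prop:flat}, the midpoint $\omega$ of $u^+$ and $u'^+$ lies in both $\partial\Min(z_u)$ and $\partial\Min(z_{u'})$.

Let $r$ be a ray to $\omega$, and let $y\in Y$. By Lemma~\ref{lem:parabolic} there are $g_j\in B_u$ and $g_j'\in B_{u'}$ such that $g_jy$ and $g'_jy$ are uniformly close to $r(j)$. Since $\omega$ is at angle $\pi/3$ from both $u^+$ and $u'^+$, and $|u|=|u'|$, equation \eqref{eq:half} shows that $\ell(g_j)$ and $\ell(g'_j)$ both equal $j/|u|+O(1)$. So the elements $g_j^{-1}g'_j$ have bounded length and finitely many images in $\bar B_v$. They therefore form a finite subset of $B_v$. For some $i$ and infinitely many $j$ we get
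\[
g_jg_i^{-1}=g'_jg_i'^{-1}\in B_u\cap B_{u'}=\{1\}.
\]
This is impossible, because $\ell(g_j)\to\infty$.
\end{proof}

\subsection{The Obstruction in Rank Four}
Let $c\in\nc{W}$ have rank four. Call two elements of rank two in $[1,c]$ \emph{linked} if they are conjugate under a power of $c$, or if they lie below a common special coatom.

\begin{proposition}\label{prop:criterion}
Suppose that the following conditions hold in $[1,c]$.
\begin{enumerate}[(a)]
\item Every element of rank two lies below a special coatom.
\item Any two elements of rank two are joined by a sequence of linked elements.
\item There are special coatoms $v_0,v_1,v_2$ whose pairwise meets have rank two, and $v_0\wedge v_1\wedge v_2=1$.
\end{enumerate}
Then $c$ has no model.
\end{proposition}
\begin{proof}
Let $Y$ be a model of $c$, and let $v$ be a special coatom. By Lemma~\ref{lem:parabolic}, $\Min(z_v)=\R\times Y_v$, where $Y_v$ is a model of $v$. The atoms of $v$ are conjugate in $B_v$, so $g\in B_v$ translates the first factor by $\ell(g)|v|/3$. Proposition~\ref{prop:rigid} shows that the atoms $t$ of $v$ have a common translation length in $Y$, that the coatoms $u$ of $v$ do as well, and that
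\[
|t|^2-\tfrac19|v|^2=|u|^2-\tfrac49|v|^2.
\]
By (a) and (b), the numbers $|t|$ and $|u|$ are constant over all elements of ranks one and two in $[1,c]$. Rescale so that $|t|^2=3$. Lemma~\ref{lem:average} gives $|u|^2=4$, and so $|v|^2=3$. For every chain $t<u<v$ with $v$ special we thus have
\begin{equation}\label{eq:gram}
\langle t,u\rangle=2,\qquad\langle t,v\rangle=1,\qquad\langle u,v\rangle=2.
\end{equation}
In particular $\angle(u^+,v^+)=\theta$, where $\cos^2\theta=1/3$.

Let $i\neq j$, let $u=v_i\wedge v_j$, choose an atom $t\leq u$, and put $A=\langle z_t,z_u\rangle$. By \eqref{eq:gram}, the translation vectors of $v_i$ and $v_j$ have the same component in the Euclidean factor of $\Min(A)$, namely half the vector of $u$. This component has squared norm $1$. Their components in $Y_A$ have squared norm $2$, and they point to antipodes by Lemma~\ref{lem:straight}(ii). Hence
\[
\cos\angle(v_i^+,v_j^+)=\frac{1-2}{3}=\cos2\theta,
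\]
and $u^+$ is the midpoint of the geodesic from $v_i^+$ to $v_j^+$.

The triangle $v_0^+v_1^+v_2^+$ has perimeter $6\theta<2\pi$. The vertices of its comparison triangle are three vertices of a regular tetrahedron inscribed in the unit sphere, so the midpoints of its sides are at mutual distance $\pi/2$. Put $u=v_0\wedge v_1$ and $u'=v_0\wedge v_2$. The CAT(1) inequality gives $\angle(u^+,u'^+)\leq\pi/2$ in $\partial Y$.

Let $\varphi$ be the angle between the attracting points of $u$ and $u'$ in $\partial Y_{v_0}$. Computing in $\R\times Y_{v_0}$, we find
\[
0\leq\cos\angle(u^+,u'^+)=\tfrac13+\tfrac23\cos\varphi.
\]
Thus $\varphi\leq2\pi/3$. Since $u\wedge u'=1$, this contradicts Proposition~\ref{prop:corner}.
\end{proof}

\subsection{The Proof}

\begin{theorem}\label{thm:gddn}
If $W$ has a parabolic subgroup of type $G(d,d,4)$ with $d\geq2$, then $B(W)$ is not CAT(0).
\end{theorem}
\begin{proof}
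By Lemma~\ref{lem:parabolic} it suffices to check the conditions of Proposition~\ref{prop:criterion} for $\nc{G(d,d,4)}$. Take the Coxeter element that permutes the first three coordinate axes cyclically and preserves the fourth. Call the $d$ reflections that exchange the axes $i$ and $4$ the \emph{spokes at $i$}. All spokes are atoms, and the spokes at $i$ are the atoms of an element $E_i$ of rank two.

The coatoms are as follows, where $\{i,j,k\}=\{1,2,3\}$. See \cite{BC}, or the list in \cite[Section~3.5]{muehle}, which is also valid for $d=2$.
\begin{itemize}
\item There are three coatoms $v_{ij}=E_i\vee E_j$ of type $G(d,d,3)$, acting on the coordinates $i,j,4$.
\item There are three reducible coatoms. Each is the product of some $E_i$ with a reflection exchanging the axes $j$ and $k$.
\item There are $3d$ coatoms of type $A_3$. Each lies above one spoke at each of $1$, $2$ and $3$.
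\end{itemize}
An element of rank two lies below at least two coatoms, and two reducible coatoms share no atom. This proves (a). A coatom of the third kind shares two atoms, and hence an element of rank two, with $v_{12}$. Moreover $v_{ij}\wedge v_{ik}=E_i$. This proves (b). Since $E_1\wedge E_2=1$, the coatoms $v_{12},v_{13},v_{23}$ satisfy (c).
\end{proof}

\section{The Exceptional Groups}\label{sec:exc}

\begin{theorem}\label{thm:exc}
The braid groups of $G_{29}$, $G_{33}$ and $G_{34}$ are not CAT(0).
\end{theorem}

We prove this in the next two paragraphs.

\subsubsection*{The Groups $G_{33}$ and $G_{34}$}
Both have a parabolic subgroup of type $G(3,3,4)$ \cite[Appendix~C]{OT}, so Theorem~\ref{thm:gddn} applies.

\subsubsection*{The Group $G_{29}$}
We verify the conditions of Proposition~\ref{prop:criterion} in coordinates where this can be done by hand. Let $e_k$, for $k\in\Z/5$, be the standard basis of $\mathbb{C}^5$, and let $i=\sqrt{-1}$. Equip $V=\mathbb{C}^5/\mathbb{C}(1,1,1,1,1)$ with the Hermitian form
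\[
(x,y)=\sum x_k\bar y_k-\tfrac15\Bigl(\sum x_k\Bigr)\Bigl(\sum\bar y_k\Bigr).
\]
Consider the roots $e_j-e_k$ and $r(j;kl)=e_j+i(e_k+e_l)$, with distinct indices. They have squared norm $2$ and span $10+30$ lines.

The reflections $t_\alpha(x)=x-(x,\alpha)\alpha$ permute these lines. By symmetry it suffices to check this for $\alpha=r(0;12)$, which is a direct computation. They thus generate an irreducible finite reflection group of rank four over $\mathbb{Q}(i)$, belonging to a system of $40$ lines. By the classification \cite{LT} this group is $G_{29}$. Its center is generated by the scalar $i$.

Let $\sigma e_k=e_{k+1}$ and $\gamma=i\sigma$. The eigenvalues of $\gamma$ are primitive twentieth roots of unity. No eigenvector is orthogonal to a root, because a sum of two distinct fifth roots of unity does not have modulus one. So $\gamma$ is a Coxeter element.

If $t_\alpha$ is an atom, then $t_\alpha\gamma$ fixes a line. This line must be spanned by $(1-\gamma)^{-1}\alpha$, and we must have $((1-\gamma)^{-1}\alpha,\alpha)=1$. Here
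\[
(1-i)(1-\gamma)^{-1}=1+i\sigma-\sigma^2-i\sigma^3+\sigma^4.
\]
There are eight $\sigma$-orbits of lines. The condition fails for the orbits of $e_0-e_2$, $r(0;12)$ and $r(0;23)$. Since $\nc{G_{29}}$ has $25$ atoms \cite[Section~4]{muehle}, the atoms are given by the other five orbits. These are the orbits of
\[
s_0=e_0-e_1,\quad w_0=r(0;14),\quad p_0=r(0;34),\quad q_0=r(0;13),\quad m_0=r(0;24).
\]
We put $s_k=\sigma^ks_0$, and similarly for the other letters. We denote the coatom $t_\alpha\gamma$ by the corresponding capital letter.

The following table is obtained by listing the roots orthogonal to each fixed vector. Their number determines the type. For $P_0$ there are two further roots, $e_2-e_4$ and $r(4;12)$, which are not atoms. In each row the number of atoms listed equals the number of atoms of an element of that type, so all of them lie below the coatom.
\[
\begin{array}{c|l|c|l}
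&\text{fixed vector}&\text{type}&\text{atoms}\\ \hline
S_0&(0,i,-1,-i,1)&A_3&w_4,p_1,p_2,q_0,m_0,m_3\\
W_0&(i,i,-1,-i,2+i)&A_3&s_0,p_2,p_3,q_1,m_0,m_3\\
P_0&(-i,1,i,i,i)&G(4,4,3)&s_2,s_3,w_1,w_2,p_1,p_3,q_3,m_1,m_2,m_4\\
Q_0&(1,1+2i,i-2,-i,1)&A_2\times A_1&s_4,w_3,p_1,m_3\\
M_0&(1,i,i,-1,1)&B_3&s_1,s_4,w_1,w_4,p_0,p_2,p_3,q_1,m_2
\end{array}
\]
The other coatoms arise by shifting indices, that is, by conjugating with powers of $\gamma$. The special coatoms are the $S_k$, $W_k$ and $P_k$.

Up to a shift, the pairs of non-special coatoms that share at least two atoms are those appearing in
\[
M_0\wedge Q_1\leq S_0,\qquad M_0\wedge Q_2\leq W_1,\qquad M_0\wedge Q_4\leq S_4,\qquad M_0\wedge M_2\leq P_4.
\]
This proves (a). The atoms $p_3,m_1,m_4$ lie below each of $S_1$, $W_1$ and $P_0$, which proves (b). Finally, the sets of atoms of $P_0\wedge P_1$, $P_1\wedge P_2$ and $P_0\wedge P_2$ are
\[
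\{s_3,w_2,m_2\},\qquad\{s_4,w_3,m_3\},\qquad\{p_3,m_1,m_4\}.
\]
These meets have rank two and no common atom, which proves (c). This completes the proof of Theorem~\ref{thm:exc}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For $n\geq4$, the group $G(d,d,4)$ is a parabolic subgroup of $G(d,d,n)$. Now apply Theorems~\ref{thm:gddn} and~\ref{thm:exc}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:all}]
In rank three, the complex $K$ of Section~\ref{sec:flats} is a model of $\gamma$. The same construction gives a tree in rank two and a point in rank one. Compare \cite{BM}.

The non-real irreducible well-generated groups of rank at least four are $G(d,1,n)$ and $G(d,d,n)$ with $d\geq3$, together with $G_{29}$, $G_{32}$, $G_{33}$ and $G_{34}$. The braid group of $G_{32}$ is the classical braid group on five strands, and that of $G(d,1,n)$ has finite index in the classical braid group on $n+1$ strands \cite{BMR}. Theorem~\ref{thm:known} covers $G_{32}$ and $G(d,1,n)$ with $n\leq6$, and Theorem~\ref{thm:main} covers the rest.
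\end{proof}

\subsection{The Scope of the Method}
The case $d=2$ of Theorem~\ref{thm:gddn} also applies to the real groups $D_n$ with $n\geq4$, and to $E_6$, $E_7$ and $E_8$. We have not treated $F_4$ and $H_4$, nor the group $G_{31}$, which is not well-generated. Our arguments use that conjugate elements of $B(W)$ have equal translation lengths, so they do not decide whether some subgroup of finite index is CAT(0).

\section{Applications}\label{sec:app}

\begin{corollary}
Let $W$ be as in Theorem~\ref{thm:main}. The space of regular orbits of $W$ is not homotopy equivalent to any compact, locally CAT(0) geodesic space. In particular, the dual braid complex of $W$ carries no locally CAT(0) geodesic metric.
\end{corollary}
\begin{proof}
Both spaces have fundamental group $B(W)$. By the Cartan--Hadamard theorem \cite[II.4.1]{BH}, the fundamental group of a compact, locally CAT(0) geodesic space is CAT(0).
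\end{proof}

Garside groups act geometrically on Helly graphs \cite{HO}. Theorem~\ref{thm:main} therefore separates two notions of nonpositive curvature among the complex braid groups.

\begin{corollary}
The braid groups in Theorem~\ref{thm:main} are Garside groups and Helly groups which are not CAT(0).
\end{corollary}

\begin{thebibliography}{99}
\bibitem{bessis03} D.~Bessis, \emph{The dual braid monoid}, Ann. Sci. \'Ecole Norm. Sup. 36 (2003).
\bibitem{bessis15} D.~Bessis, \emph{Finite complex reflection arrangements are $K(\pi,1)$}, Ann. of Math. 181 (2015).
\bibitem{BC} D.~Bessis and R.~Corran, \emph{Non-crossing partitions of type $(e,e,r)$}, Adv. Math. 202 (2006).
\bibitem{bestvina} M.~Bestvina, \emph{Non-positively curved aspects of Artin groups of finite type}, Geom. Topol. 3 (1999).
\bibitem{BKS} M.~Bestvina, B.~Kleiner and M.~Sageev, \emph{Quasiflats in CAT(0) 2-complexes}, Algebr. Geom. Topol. 16 (2016).
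\bibitem{BM} T.~Brady and J.~McCammond, \emph{Braids, posets and orthoschemes}, Algebr. Geom. Topol. 10 (2010).
\bibitem{BH} M.~Bridson and A.~Haefliger, \emph{Metric Spaces of Non-Positive Curvature}, Springer, 1999.
\bibitem{BMR} M.~Brou\'e, G.~Malle and R.~Rouquier, \emph{Complex reflection groups, braid groups, Hecke algebras}, J. Reine Angew. Math. 500 (1998).
\bibitem{CMW} R.~Charney, J.~Meier and K.~Whittlesey, \emph{Bestvina's normal form complex and the homology of Garside groups}, Geom. Dedicata 105 (2004).
\bibitem{choi} W.~Choi, \emph{The existence of metrics of nonpositive curvature on the Brady--Krammer complexes for finite-type Artin groups}, Ph.D. thesis, Texas A\&M University, 2004.
\bibitem{CP} J.~Crisp and L.~Paoluzzi, \emph{On the classification of CAT(0) structures for the 4-string braid group}, Michigan Math. J. 53 (2005).
\bibitem{gersten} S.~Gersten, \emph{The automorphism group of a free group is not a CAT(0) group}, Proc. Amer. Math. Soc. 121 (1994).
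\bibitem{godelle} E.~Godelle, \emph{Parabolic subgroups of Garside groups}, J. Algebra 317 (2007).
\bibitem{HKS} T.~Haettel, D.~Kielak and P.~Schwer, \emph{The 6-strand braid group is CAT(0)}, Geom. Dedicata 182 (2016).
\bibitem{HO} J.~Huang and D.~Osajda, \emph{Helly meets Garside and Artin}, Invent. Math. 225 (2021).
\bibitem{jeong} S.~Jeong, \emph{The seven-strand braid group is CAT(0)}, Manuscripta Math. 171 (2023).
\bibitem{KL} M.~Kapovich and B.~Leeb, \emph{Actions of discrete groups on nonpositively curved spaces}, Math. Ann. 306 (1996).
\bibitem{kleiner} B.~Kleiner, \emph{The local structure of length spaces with curvature bounded above}, Math. Z. 231 (1999).
\bibitem{leeb} B.~Leeb, \emph{A characterization of irreducible symmetric spaces and Euclidean buildings of higher rank by their asymptotic geometry}, Bonner Math. Schriften 326 (2000).
\bibitem{LT} G.~Lehrer and D.~Taylor, \emph{Unitary Reflection Groups}, Cambridge University Press, 2009.
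\bibitem{muehle} H.~M\"uhle, \emph{EL-shellability and noncrossing partitions associated with well-generated complex reflection groups}, European J. Combin. 43 (2015).
\bibitem{openai} OpenAI, \emph{An Artin group with no geometric CAT(0) action}, preprint, 2026, github.com/openai/math.
\bibitem{OT} P.~Orlik and H.~Terao, \emph{Arrangements of Hyperplanes}, Springer, 1992.
\bibitem{PV} C.~Postel-Vinay, \emph{The geometric combinatorics of $k$-shuffle braid groups}, arXiv:2610.28986.
\bibitem{RRS} V.~Reiner, V.~Ripoll and C.~Stump, \emph{On non-conjugate Coxeter elements in well-generated reflection groups}, Math. Z. 285 (2017).
\bibitem{ripoll} V.~Ripoll, \emph{Orbites d'Hurwitz des factorisations primitives d'un \'el\'ement de Coxeter}, J. Algebra 323 (2010).
\bibitem{ruane} K.~Ruane, \emph{Dynamics of the action of a CAT(0) group on the boundary}, Geom. Dedicata 84 (2001).
\end{thebibliography}

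\end{document}
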